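\documentclass[10pt]{amsart}

\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{tikz}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Vreg}{V^{\mathrm{reg}}}
\newcommand{\bpi}{\boldsymbol{\pi}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The BMM symmetrising trace conjecture via straight segments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short geometric proof of the BMM symmetrising trace conjecture for the groups $G_4$, $G_5$, $G_6$, $G_7$, $G_8$. It uses no computer and no case distinction, and it applies unchanged to every complex reflection group. The segments joining a regular orbit to a generic point form a basis of the generic Hecke algebra, and the canonical trace is given by the coefficient of the longest segment.
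\end{abstract}

\maketitle

\section{Introduction}

In 1998, Brou\'e, Malle and Rouquier \cite{BMR} defined the Hecke algebra of a complex reflection group $W$ in terms of paths in the complement of the reflecting hyperplanes. Two properties of Iwahori--Hecke algebras were expected to survive in this generality. According to the ``freeness conjecture'' of \cite{BMR}, the algebra has a basis with $|W|$ elements. According to the ``symmetrising trace conjecture'' of Brou\'e, Malle and Michel \cite{BMM}, it carries a non-degenerate trace that deforms the usual trace of the group algebra and behaves well when the parameters are inverted.

Both statements are now known, through the classification of complex reflection groups. For the second one, Malle and Michel \cite{MM10} dealt with $G_4$, $G_{12}$, $G_{22}$ and $G_{24}$. Boura, Chavli, Chlouveraki and Karvounis \cite{BCCK} then settled $G_4,\ldots,G_8$, starting from bases constructed by Chavli \cite{Ch}. The remaining groups up to $G_{15}$ followed in \cite{BCC,ChPf}, and the list was recently completed by Chavli, Chlouveraki, Pfeiffer and Psaromiligkos \cite{CCPP}, to whom we refer for the full history. The proofs for $G_4,\ldots,G_8$ in \cite{BCCK,ChPf,CCPP} have two steps, which are carried out for each group:
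\begin{itemize}
\item[(1)] One looks for a basis in which the coefficient of $1$ is a trace function. This fails for many natural bases. \smallbreak
\item[(2)] One determines the multiplication in this basis, and verifies the required properties of the trace with the help of a computer.
\end{itemize}

Here we work with paths instead of generators and relations, and neither the search nor the computation is needed. We obtain a new proof of the following result.

\begin{thm}\label{main}
The groups $G_4$, $G_5$, $G_6$, $G_7$, $G_8$, and more generally all complex reflection groups, satisfy the BMM symmetrising trace conjecture.
\end{thm}

Let us describe the idea. Take a regular orbit $Wx$ and join each of its points to a generic point $y$ by a straight segment. When $y$ moves, one of these segments may sweep across a reflecting hyperplane. The Hecke relation shows that the segment then changes only by a scalar and by a combination of \emph{shorter} segments (Proposition~\ref{key}). Everything else follows from this fact. The $|W|$ segments span the Hecke algebra. If $y$ is close to $-x$, the longest segment is the one starting at $x$, and its coefficient is a linear form. Suitably normalised, this form is unchanged when $x$ moves, so it is a trace. Reversing paths preserves lengths, which gives the condition on the inversion of parameters. Finally, pairing the segments from $Wx$ to $y$ with those from $y$ to $-Wx$ gives a triangular matrix, so the trace is non-degenerate.

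Apart from the definitions, we use only one result on Hecke algebras: a spanning set with $|W|$ elements is a basis (Theorem~\ref{span}). It was proved in \cite{BMR} by a case-free argument, and the earlier proofs rely on it too. In particular, we do not assume the freeness conjecture, but recover it on the way.

The method has some antecedents, although no result from them is used. Bases indexed by a regular orbit, and built from a generic linear form, occur in the Picard--Lefschetz arguments of Grinberg \cite{Gr} and of Grinberg, Vilonen and Xue \cite{GVX}. Our filtration by length imitates the filtrations of Morse theory and of the Stokes phenomenon. Geodesics issuing from a basepoint were used by Allcock and Basak \cite{AB} to find generators of braid-like groups.

Sections~\ref{sym tr} and~\ref{Conjectures} contain the definitions and the statements of the conjectures. In Section~\ref{Segments} we prove the proposition on segments, and we derive from it the basis, the trace and the condition on the inversion of parameters. In Section~\ref{Results} we prove non-degeneracy and conclude.

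\section{Symmetrising traces}\label{sym tr}

Let $R$ be a commutative ring and let $\Lambda$ be an $R$-algebra with a finite $R$-basis $(b_i)_{i\in I}$. A linear form $\tau:\Lambda\to R$ is a \emph{trace function} if $\tau(hh')=\tau(h'h)$ for all $h,h'\in\Lambda$. It is a \emph{symmetrising trace} if, in addition, the Gram matrix $(\tau(b_ib_j))_{i,j\in I}$ is invertible over $R$. For example, if $G$ is a finite group, then $g\mapsto\delta_{1g}$ defines a symmetrising trace on $R[G]$, called the \emph{canonical} one.

We will not compute any Gram matrix, thanks to the following observation.

\begin{lem}\label{criterion}
Let $\tau$ be a trace function on $\Lambda$. If there is a family $(g_j)_{j\in I}$ in $\Lambda$ such that the matrix $(\tau(b_ig_j))_{i,j\in I}$ is invertible over $R$, then $\tau$ is a symmetrising trace.
\end{lem}

\begin{proof}
This matrix is the product of the Gram matrix with the matrix of coordinates of the $g_j$. Hence the determinant of the Gram matrix divides a unit.
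\end{proof}

\section{Conjectures}\label{Conjectures}

The definitions in this section are those of \cite[\S2, \S4]{BMR}. Let $V$ be a finite dimensional complex vector space and let $W\subset\mathrm{GL}(V)$ be a non-trivial finite group generated by pseudo-reflections. We fix a $W$-invariant Hermitian inner product on $V$ and denote its \emph{real part} by $\ip{\ }{\ }$. Let $\cA$ be the set of reflecting hyperplanes. The pointwise stabiliser of $H\in\cA$ is cyclic of some order $e_H$. It is generated by the element $s_H$ acting on the complex line $H^\perp$ as $\exp(2\pi i/e_H)$.

By Steinberg's theorem \cite{St}, the group $W$ acts freely on $\Vreg:=V\setminus\bigcup_{H\in\cA}H$. Fix $x_0\in\Vreg$. The \emph{braid group} is $B(W):=\pi_1(\Vreg/W,x_0)$. We compose paths from left to right (the other convention leads to the opposite algebra, and to the same conjectures). A path in $\Vreg$ from $x_0$ to $wx_0$ defines a braid whose image under the natural map $B(W)\to W$ is $w$. The loop $t\mapsto\exp(2\pi it)x_0$, $t\in[0,1]$, defines a braid $\bpi$. For irreducible $W$ we have $\bpi=\mathbf{z}^{|Z(W)|}$, where $\mathbf{z}$ is the usual generator $t\mapsto\exp(2\pi it/|Z(W)|)x_0$ of the centre of $B(W)$.

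Let $H\in\cA$, and consider a ball centred at a point of $H$ and meeting no other reflecting hyperplane. Let $q\notin H$ be a point of this ball, and write $q=q_H+q_\perp$ with $q_H\in H$ and $q_\perp\in H^\perp$. The arc
\begin{equation}\label{arc}
t\mapsto q_H+\exp(2\pi it/e_H)\,q_\perp,\qquad t\in[0,1],
\end{equation}
goes from $q$ to $s_Hq$, so it becomes a loop in $\Vreg/W$. Joining this loop to the basepoint by any path, we get a \emph{monodromy generator} around $H$.

Take indeterminates $u_{H,j}$, for $H\in\cA$ and $0\le j<e_H$, with $u_{wH,j}=u_{H,j}$ for all $w\in W$. From now on, $R:=\Z[u_{H,j}^{\pm1}]$. The \emph{generic Hecke algebra} $\cH$ is obtained from $R[B(W)]$ by imposing, for each $H\in\cA$ and each monodromy generator $\sigma$ around $H$, the relation $\prod_j(\sigma-u_{H,j})=0$. We write this \emph{Hecke relation} as
\begin{equation}\label{hecke}
\sigma^{e_H}=c_{H,0}+c_{H,1}\,\sigma+\dots+c_{H,e_H-1}\,\sigma^{e_H-1},\qquad c_{H,j}\in R.
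\end{equation}
The image of $\beta\in B(W)$ in $\cH$ is denoted by $T_\beta$.

Let $r\mapsto r^*$ be the automorphism of $R$ that inverts every $u_{H,j}$. Since $\prod_j(\sigma^{-1}-u_{H,j}^{-1})$ is a unit multiple of $\prod_j(\sigma-u_{H,j})$, the rule $(rT_\beta)^*:=r^*T_\beta^{-1}$ extends $*$ to an involutive ring anti-automorphism of $\cH$.

The three conjectures below come from \cite[\S4]{BMR}, \cite[2.1]{BMM} and \cite[Conjecture 2.6]{MM10} respectively.

\begin{conj}\label{BMR free}
\textbf{``The BMR freeness conjecture''} The $R$-module $\cH$ is free of rank $|W|$.
\end{conj}

\begin{conj}\label{BMM sym}
\textbf{``The BMM symmetrising trace conjecture''} The algebra $\cH$ has a symmetrising trace $\tau$ with the following properties:
\begin{enumerate}
\item The specialisation $u_{H,j}\mapsto\exp(2\pi ij/e_H)$ turns $\tau$ into the canonical symmetrising trace on the group algebra of $W$. \smallbreak
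\item For all $\beta\in B(W)$, we have $\tau(T_{\beta^{-1}})^*=\tau(T_{\beta\bpi})/\tau(T_{\bpi})$.
\end{enumerate}
\end{conj}

\begin{conj}\label{lifting}
\textbf{``The lifting conjecture''} The map $B(W)\to W$ has a set-theoretic section $w\mapsto\bw$, sending $1$ to $1$, such that the above trace satisfies $\tau(T_{\bw})=\delta_{1w}$ for all $w\in W$.
\end{conj}

We will need the following result; see \cite[proof of Theorem 4.24]{BMR} or \cite[Proposition 2.4]{Mar}. It expresses the lower bound $|W|$ on the rank of $\cH$ given by the monodromy of the Knizhnik--Zamolodchikov connection.

\begin{thm}\label{span}
If a family of $|W|$ elements spans the $R$-module $\cH$, then it is an $R$-basis of $\cH$.
\end{thm}

\section{Segments}\label{Segments}

\subsection{Paths and walls}\label{walls}

For every point of $\Vreg/W$, choose once and for all a path joining the basepoint to it; for the basepoint itself, choose the constant path. These paths close up the image of any path $\gamma$ in $\Vreg$ to a braid $\beta$, and we set $T_\gamma:=T_\beta$. This unit of $\cH$ depends only on the homotopy class of $\gamma$ with fixed endpoints, and
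\[
T_{\gamma\gamma'}=T_\gamma T_{\gamma'},\qquad T_{w\gamma}=T_\gamma\quad(w\in W),\qquad T_\gamma^*=T_\gamma^{-1}.
\]
Given any $y\in\Vreg$, path lifting shows that every $T_\beta$ equals $T_\gamma$ for some path $\gamma$ from $y$ to a point of $Wy$. If $\gamma$ is an arc as in \eqref{arc}, then $T_\gamma$ satisfies \eqref{hecke}.

When the segment $[x,y]$ is contained in $\Vreg$, we write $T(x,y)$ for the element attached to it. Thus $T(wx,wy)=T(x,y)$ and $T(x,y)^*=T(x,y)^{-1}=T(y,x)$. Moreover,
\begin{equation}\label{triangle}
T(x,y)\,T(y,z)=T(x,z)\quad\text{if the convex hull of $x,y,z$ lies in $\Vreg$.}
\end{equation}

Let $x\in\Vreg$. The $|W|$ points of $Wx$ have the same norm, so
\begin{equation}\label{CS}
\ip{b}{a}<\ip{a}{a}\quad\text{for all distinct } a,b\in Wx.
\end{equation}
The \emph{walls} of $x$ are the real hyperplanes of $V$ of the form
\[
H+\RR a\quad(H\in\cA,\ a\in Wx)\qquad\text{or}\qquad(a-b)^\perp\quad(a,b\in Wx,\ a\ne b).
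\]
They form a finite set, permuted by $W$. Every $H\in\cA$ is contained in the two walls $H+\RR x$ and $(x-s_Hx)^\perp$, and these are distinct because the second one does not contain $x$. Hence a point lying on at most one wall belongs to $\Vreg$.

We say that $y$ is \emph{generic} (for $x$), or that the pair $(x,y)$ is generic, if $y$ lies on no wall of $x$. Equivalently:
\begin{itemize}
\item for every $w\in W$, all non-trivial real linear combinations of $wx$ and $y$ lie in $\Vreg$; and \smallbreak
\item the numbers $\ip{wx}{y}$, for $w\in W$, are pairwise distinct.
\end{itemize}
This condition is symmetric in $x$ and $y$. Two generic points $y,y'$ are \emph{neighbours} if $[y,y']$ meets at most one wall; in that case $[y,y']\subset\Vreg$.

For $a\in Wx$ and $y$ generic, we set
\[
N(a,y):=\{b\in Wa \mid \ip{b}{y}>\ip{a}{y}\}\qquad\text{and}\qquad F(a,y):=\sum_{b\in N(a,y)}R\,T(b,y).
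\]
In other words, $F(a,y)$ is spanned by the segments from the orbit to $y$ that are shorter than $[a,y]$. Clearly,
\begin{equation}\label{nested}
b\in N(a,y)\quad\Longrightarrow\quad |N(b,y)|<|N(a,y)|\ \text{ and }\ R\,T(b,y)+F(b,y)\subseteq F(a,y).
\end{equation}

\subsection{Crossing a wall}

The next proposition is the heart of the paper.

\begin{prop}\label{key}
Let $x\in\Vreg$ and $a\in Wx$. Let $y,y'$ be generic points such that $[y,y']\subset\Vreg$.
\begin{itemize}
\item[(a)] If $N(a,y)\subseteq N(a,y')$, then $F(a,y)\,T(y,y')\subseteq F(a,y')$. \smallbreak
\item[(b)] If $y$ and $y'$ are neighbours, then $T(a,y)\,T(y,y')\in R\,T(a,y')+F(a,y')$.
\end{itemize}
\end{prop}

\begin{proof}
We prove both statements, for all $a,y,y'$, by induction on $n:=|N(a,y')|$. Statement (a) for $n$ will follow from (b) for smaller values, and (b) for $n$ will follow from (a) for $n$.

\smallbreak
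(a) By \eqref{triangle}, the statement is unaffected if we move $y'$ slightly. So we may assume that $[y,y']$ avoids the intersections of two distinct walls, which have real codimension $2$. We can then subdivide the segment at generic points $y=y_0,y_1,\ldots,y_m=y'$ so that consecutive points are neighbours. By hypothesis, none of the linear forms $\ip{b-a}{\cdot\,}$, with $b\in Wx$, passes from positive to negative values along the segment. Hence $N(a,y_k)\subseteq N(a,y_{k+1})$ for all $k$.

Let $b\in N(a,y_k)$. By \eqref{nested} we have $|N(b,y_{k+1})|<n$, so the induction hypothesis gives
\[
T(b,y_k)\,T(y_k,y_{k+1})\in R\,T(b,y_{k+1})+F(b,y_{k+1})\subseteq F(a,y_{k+1}).
\]
Thus $F(a,y_k)\,T(y_k,y_{k+1})\subseteq F(a,y_{k+1})$ for all $k$, and (a) follows.

\smallbreak
(b) Let $\Delta$ be the convex hull of $a,y,y'$. If $\Delta\subset\Vreg$, we conclude by \eqref{triangle}. Otherwise, $\Delta$ contains a point $p$ of some $H\in\cA$. This point lies strictly between $a$ and some $v\in[y,y']$, so $v$ belongs to the wall $E:=H+\RR a$. Therefore $E$ is the unique wall meeting $[y,y']$, and it meets it only at $v$. As $E$ determines $H=E\cap iE$, no other reflecting hyperplane meets $\Delta$.

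Put $e:=e_H$ and $s:=s_H$. Let $\alpha$ be the complex linear form with kernel $H$ such that $\alpha(a)=1$. Then $\alpha(v)$ is a negative real number, and $\alpha(y)$, $\alpha(y')$ lie on opposite sides of the real axis. We assume that $\operatorname{Im}\alpha(y')<0$, as in Figure~\ref{fig}. For the other case, change the signs of all angles, replace $s$ and $\sigma$ below by their inverses, and use the image of \eqref{hecke} under $*$.

\begin{figure}[ht]
\begin{tikzpicture}[scale=0.9,font=\small]
\fill[gray!15] (4.5,0)--(-3.5,0)--(-3.5,-2)--cycle;
\draw (4.5,0)--(-3.5,2)--(-3.5,-2)--cycle;
\draw[dashed] (4.5,0)--(-3.5,0);
\draw[dotted,thick] (0,0) circle (0.65);
\draw (200:0.65)--(-3.5,-2);
\fill (4.5,0) circle (1.5pt) node[right] {$a$};
\fill (-3.5,2) circle (1.5pt) node[left] {$y$};
\fill (-3.5,0) circle (1.5pt) node[left] {$v$};
\fill (-3.5,-2) circle (1.5pt) node[left] {$y'$};
\draw[fill=white] (0,0) circle (2pt) node[above] {$p$};
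\fill (200:0.65) circle (1.5pt) node[below] {$q$};
\fill (320:0.65) circle (1.5pt) node[right] {$sq$};
\fill (80:0.65) circle (1.5pt) node[above left] {$s^2q$};
\end{tikzpicture}
\caption{The images under $\alpha$ of the points in the proof, for $e=3$.}\label{fig}
\end{figure}

Choose a convex open set $U\supset\Delta$ meeting no reflecting hyperplane other than $H$, and an open ball $U_0\subset U$ centred at $p$. The \emph{winding} of a path in $U\setminus H$ is the variation of $\arg\alpha$ along it. Homotheties with centre $p$ shrink any loop of $U\setminus H$ into $U_0\setminus H$, which deformation retracts onto a circle around $H$. Consequently, two paths in $U\setminus H$ with the same endpoints and the same winding are homotopic in $U\setminus H\subset\Vreg$.

Let $\Delta'$ be the triangle with vertices $a,v,y'$. The form $\alpha$ maps it bijectively onto a triangle of $\CC$ that contains a lower half-disc centred at $\alpha(p)=0$. Generic points are dense in $\Delta'$, because no wall contains $y'$. We can thus choose a generic point $q\in\Delta'\cap U_0$ such that $\theta:=\arg\alpha(q)$ lies in $(-\pi,-\pi+\pi/e)$. Then
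\begin{equation}\label{angles}
|\theta+2\pi j/e|<|\theta|<\pi\qquad\text{for } 1\le j\le e-1.
\end{equation}

Let $\sigma\in\cH$ be the element attached to the arc \eqref{arc} starting at $q$. Its power $\sigma^j$ is attached to the arc from $q$ to $s^jq$ with winding $2\pi j/e$. Comparing windings, we obtain
\begin{align}
T(a,y)\,T(y,y')&=T(a,q)\,\sigma^e\,T(q,y'),\label{w1}\\
T(a,q)\,T(q,y')&=T(a,y'),\label{w2}\\
T(a,q)\,\sigma^j&=T(a,s^jq)=T(s^{-j}a,q)\qquad(1\le j\le e-1).\label{w3}
\end{align}
Indeed, let $\varphi\in(-\pi,0)$ be the argument of $\alpha(y')$. The two paths have winding $\varphi+2\pi$ in \eqref{w1} and $\varphi$ in \eqref{w2}. In the first equality of \eqref{w3} they have winding $\theta+2\pi j/e$, by \eqref{angles}.

Now decompose $a=a_H+a_\perp$ and $q=q_H+q_\perp$ along $H\oplus H^\perp$. Since $q_\perp=\alpha(q)\,a_\perp$, we have
\[
\ip{s^{-j}a}{q}=\ip{a}{s^jq}=\ip{a_H}{q_H}+|a_\perp|\,|q_\perp|\cos(\theta+2\pi j/e).
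\]
So \eqref{angles} shows that $s^{-j}a\in N(a,q)$ for $1\le j\le e-1$. The Hecke relation and \eqref{w3} now give
\begin{equation}\label{local}
T(a,q)\,\sigma^e\in c_{H,0}\,T(a,q)+F(a,q).
\end{equation}

It remains to travel from $q$ to $y'$. The segment $[q,y']$ lies in $U\setminus H$, because $\operatorname{Im}\alpha<0$ on it. Let $b\in Wx\setminus N(a,y')$. The linear form $\ip{b-a}{\cdot\,}$ is non-positive at $y'$. It is also non-positive at $v$, since no wall meets $(v,y']$, and at $a$, by \eqref{CS}. Hence it is non-positive at $q\in\Delta'$. This proves that $N(a,q)\subseteq N(a,y')$, and (a) yields $F(a,q)\,T(q,y')\subseteq F(a,y')$. Multiplying \eqref{local} on the right by $T(q,y')$, and using \eqref{w1} and \eqref{w2}, we get
\begin{equation}\label{jump}
T(a,y)\,T(y,y')\in c_{H,0}\,T(a,y')+F(a,y'),
\end{equation}
as required.
\end{proof}

\subsection{The basis}

\begin{thm}\label{basis}
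For every generic pair $(x,y)$, the family $(T(a,y))_{a\in Wx}$ is an $R$-basis of $\cH$.
\end{thm}

\begin{proof}
Let $M(y)$ be the span of this family. Since $T(a,wy)=T(w^{-1}a,y)$, we have $M(wy)=M(y)$ for all $w\in W$. By Proposition~\ref{key}(b), we have $M(y')\,T(y',y'')\subseteq M(y'')$ whenever $y'$ and $y''$ are neighbours.

Any path $\gamma$ in $\Vreg$ from $y$ to $wy$ is homotopic to a polygonal path with generic vertices that avoids the intersections of two distinct walls. After subdivision, consecutive vertices are neighbours. Hence $M(y)\,T_\gamma\subseteq M(wy)=M(y)$, and so $M(y)$ is a right ideal of $\cH$. It contains the unit $T(x,y)$, so it equals $\cH$. We conclude by Theorem~\ref{span}.
\end{proof}

\subsection{The trace}\label{trace}

We call an open ball $D\subset\Vreg$ \emph{small} if $\ip{wz}{z'}<\ip{z}{z'}$ for all $z,z'\in D$ and all $w\in W\setminus\{1\}$. By \eqref{CS}, the small balls cover $\Vreg$. If $D$ is small, then so are $-D$ and $wD$ for $w\in W$.

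Let $D$ be small, and let $(x,y)\in D\times(-D)$ be generic. Then $N(x,y)=Wx\setminus\{x\}$, that is, $[x,y]$ is the longest segment from $Wx$ to $y$. Likewise $N(y,x)=Wy\setminus\{y\}$. As $T(wx,y)^*=T(w^{-1}y,x)$, it follows that
\begin{equation}\label{reverse}
F(x,y)^*=F(y,x).
\end{equation}
We define
\[
K_x:=F(x,y)\,T(y,-x).
\]
If $y'\in-D$ is another generic point, then Proposition~\ref{key}(a), applied in both directions, gives $F(x,y)\,T(y,y')=F(x,y')$. So $K_x$ does not depend on $y$. It does not depend on $D$ either, since two small balls containing $x$ meet in a neighbourhood of $x$. Thus $K_x$ is defined for every $x\in\Vreg$, and $K_{wx}=K_x$ for all $w\in W$. By Theorem~\ref{basis},
\begin{equation}\label{complement}
\cH=R\,T(x,y)\,T(y,-x)\oplus K_x\qquad\text{for every generic pair } (x,y)\in D\times(-D).
\end{equation}

\begin{lem}\label{moving}
Let $\gamma$ be a path in $\Vreg$ from $x$ to $x'$, and let $-\gamma$ be the path $t\mapsto-\gamma(t)$. Then
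\[
T_\gamma\,K_{x'}=K_x\,T_{-\gamma}\qquad\text{and}\qquad K_x^*=K_{-x}.
\]
\end{lem}

\begin{proof}
For the first equality, we may assume after subdivision that $\gamma$ lies in a small ball $D$. Choose $y\in-D$ generic for both $x$ and $x'$. By \eqref{reverse} and the definition of $K_y$, we have $F(x,y)=F(y,x)^*=T(x,-y)\,K_y^*$. Hence
\begin{equation}\label{swap}
K_x=T(x,-y)\,K_y^*\,T(y,-x),
\end{equation}
and similarly for $x'$. Applying \eqref{triangle} inside $D$ and inside $-D$, we find
\[
T(x,x')\,K_{x'}=T(x,-y)\,K_y^*\,T(y,-x')=K_x\,T(-x,-x'),
\]
which is the first equality. For the segment from $-x$ to $y$, this equality reads $T(-x,y)\,K_y=K_{-x}\,T(x,-y)$. So applying $*$ to \eqref{swap} gives $K_x^*=T(-x,y)\,K_y\,T(-y,x)=K_{-x}$.
\end{proof}

Let $\rho_x\in\cH$ be the element attached to the half-turn $t\mapsto\exp(-\pi it)x$, which goes from $x$ to $-x$. We have $\rho_{wx}=\rho_x$ for all $w\in W$. For a path $\gamma$ from $x$ to $x'$, the homotopy $(t,t')\mapsto\exp(-\pi it)\gamma(t')$ shows that $T_\gamma\,\rho_{x'}=\rho_x\,T_{-\gamma}$. Together with Lemma~\ref{moving}, this gives
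\begin{equation}\label{conj}
T_\gamma\,(K_{x'}\,\rho_{x'}^{-1})=(K_x\,\rho_x^{-1})\,T_\gamma.
\end{equation}
From now on we take $x:=x_0$, and we set $J:=K_x\,\rho_x^{-1}$. Using \eqref{conj} first for $x'\in Wx$, and then for arbitrary $x'$, we obtain
\begin{equation}\label{J}
T_\beta\,J=J\,T_\beta\quad\text{for all }\beta\in B(W),\qquad\text{and}\qquad K_{x'}=J\,\rho_{x'}\quad\text{for all }x'\in\Vreg.
\end{equation}

We now give a basis of $J$. Let $D$ be a small ball containing $x$, and take $\varepsilon\in(0,\pi)$ so small that $y_0:=-\exp(i\varepsilon)x$ lies in $-D$. The broken line with vertices $x,y_0,-x$ and the half-turn both lie in the simply connected subset $\{\lambda x\mid\lambda\ne0,\ \operatorname{Im}\lambda\le0\}$ of $\Vreg$. Therefore
\[
T(x,y)\,T(y,-x)=\rho_x
\]
for $y=y_0$, and hence for all $y$ close enough to $y_0$. We fix such a point $y\in-D$ that is generic. Then $J=F(x,y)\,T(y,x)$.

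For $w\in W$, let $\bw\in B(W)$ be the braid given by the broken line with vertices $x,wy,wx$. It is a lift of $w$, it is trivial for $w=1$, and
\[
T_{\bw}=T(w^{-1}x,y)\,T(y,x).
\]
By Theorem~\ref{basis}, the elements $T_{\bw}$ form a basis of $\cH$, and those with $w\ne1$ form a basis of $J$. We define the linear form $\tau:\cH\to R$ by
\begin{equation}\label{deftau}
\tau(T_{\bw}):=\delta_{1w}\qquad(w\in W).
\end{equation}

\begin{prop}\label{istrace}
The form $\tau$ is a trace function, and it satisfies Condition (1) of Conjecture~\ref{BMM sym}.
\end{prop}

\begin{proof}
The form $\tau$ is the projection onto the first summand of $\cH=R\oplus J$. By \eqref{J}, conjugation by any $T_\beta$ preserves $J$, and it fixes $R$ pointwise. Hence $\tau(T_\beta h)=\tau(hT_\beta)$ for all $h\in\cH$, and $\tau$ is a trace function. Condition (1) follows from \eqref{deftau}, since $T_{\bw}$ specialises to $w$.
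\end{proof}

\begin{exmp}
Let $W$ be the group of $e$-th roots of unity acting on $\CC$, let $\varepsilon<\pi/e$ and take $y=y_0$. The segments $[x,wy]$ turn around the origin by the angles $-\pi+\varepsilon+2\pi j/e$, for $0\le j<e$, and each segment $[wy,wx]$ turns by $\pi-\varepsilon$. So the basis $(T_{\bw})_{w\in W}$ is $1,\sigma,\ldots,\sigma^{e-1}$, where $\sigma$ is the monodromy generator.
\end{exmp}

\subsection{The extra condition}

\begin{prop}\label{extra}
The element $\tau(T_{\bpi})$ is a unit of $R$, and $\tau$ satisfies Condition (2) of Conjecture~\ref{BMM sym}.
\end{prop}

\begin{proof}
The two half-turns make up a clockwise full turn, so $\rho_x\,\rho_{-x}=T_{\bpi}^{-1}$. By Lemma~\ref{moving} and \eqref{J},
\[
J^*=\rho_x\,K_x^*=\rho_x\,K_{-x}=\rho_x\,J\,\rho_{-x}=J\,T_{\bpi}^{-1}.
\]
Let $h\in\cH$. Since $h-\tau(h)\in J$, we get $(h^*-\tau(h)^*)\,T_{\bpi}\in J$, that is,
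\[
\tau(h^*\,T_{\bpi})=\tau(h)^*\,\tau(T_{\bpi}).
\]
Taking $h=T_{\bpi}$ shows that $\tau(T_{\bpi})$ is a unit. Taking $h=T_{\beta^{-1}}$ then gives Condition (2).
\end{proof}

\section{Results}\label{Results}

\subsection{On the BMM symmetrising trace conjecture}

We keep the generic pair $(x,y)$ and the form $\tau$ of \S\ref{trace}. We order $Wx$ by the values of $\ip{\cdot\,}{y}$, which are distinct, and we consider the matrix $A$ with entries
\[
A_{b,a}:=\tau\bigl(T(b,y)\,T(y,-a)\,\rho_x^{-1}\bigr)\qquad(a,b\in Wx).
\]
Note that $[y,-a]\subset\Vreg$, because $y$ is generic.

\begin{thm}\label{nondeg}
The matrix $A$ is triangular, and its diagonal entries are units of $R$. Consequently, $\tau$ is a symmetrising trace on $\cH$.
\end{thm}

\begin{proof}
Let $a\in Wx$, and let $D$ be a small ball containing $a$. Each wall meets $[y,-a]$ in at most one point, so this segment contains a generic point $y'\in-D$ other than $-a$. We have $T(y,-a)=T(y,y')\,T(y',-a)$ and $N(a,y)\subseteq Wx\setminus\{a\}=N(a,y')$.

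If $\ip{b}{y}>\ip{a}{y}$, then $T(b,y)\in F(a,y)$, and Proposition~\ref{key}(a) gives
\[
T(b,y)\,T(y,-a)\in F(a,y')\,T(y',-a)=K_a=J\,\rho_x.
\]
Hence $A_{b,a}=0$, and $A$ is triangular.

Every point of the triangle with vertices $a,y,y'$ is a non-trivial real linear combination of $a$ and $y$, so it lies in $\Vreg$. By \eqref{triangle}, we have $T(a,y)\,T(y,-a)=T(a,y')\,T(y',-a)$. Thus \eqref{complement}, applied to the pair $(a,y')$, gives
\[
\cH=R\,T(a,y)\,T(y,-a)\,\rho_x^{-1}\oplus J.
\]
Applying $\tau$, we get $R=R\,A_{a,a}$. So $A_{a,a}$ is a unit and $A$ is invertible. The last assertion follows from Lemma~\ref{criterion}, with the basis $(T(b,y))_{b\in Wx}$ and the elements $g_a:=T(y,-a)\,\rho_x^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{nondeg}, the form $\tau$ is a symmetrising trace. By Propositions~\ref{istrace} and~\ref{extra}, it satisfies both conditions of Conjecture~\ref{BMM sym}.
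\end{proof}

Formula \eqref{deftau} now also proves Conjecture~\ref{lifting}, in the following form.

\begin{thm}
Every complex reflection group satisfies the lifting conjecture, and the lifts can be chosen to form a basis of $\cH$.
\end{thm}

\begin{rem}
The construction can be compared with the computer calculations of \cite{BCCK}. Move a point along a segment in general position from near $-\exp(-i\varepsilon)x$ to near $-\exp(i\varepsilon)x$. It crosses each wall $H+\RR x$ once, in the direction considered in \eqref{jump}. Meanwhile the element attached to the broken line from $x$ to $-x$ through this point changes from $T_{\bpi}\,\rho_x$ to $\rho_x$. Hence
\[
\tau(T_{\bpi})=\prod_{H\in\cA}c_{H,0}.
\]
The reflecting hyperplanes of $G_7$ form orbits of sizes $6$, $4$ and $4$. In the notation of \cite{BCCK}, we recover the value $\tau(z^{12})=b^6e^4h^4$ that appears in the appendix of that paper.
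\end{rem}

\subsection{On the BMR freeness conjecture}

Conjecture~\ref{BMR free} was established group by group, through the work of many authors (see \cite[\S2.2]{CCPP}). None of that work enters the proof of Theorem~\ref{basis}, which therefore gives a case-free proof of the following.

\begin{thm}
Every complex reflection group satisfies the BMR freeness conjecture.
\end{thm}

\end{document}
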